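\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}

\title{Positivity of nonnegative solutions of semilinear elliptic
equations on nonsmooth symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonnegative solutions of the problem
\[
\De u+f(u)=0\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
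\]
where $f$ is locally Lipschitz and $f(0)$ may be negative. The bounded
domain $\Om\subset\R^N$, $N\ge2$, is convex in $x_1$ and symmetric about
the hyperplane $\{x_1=0\}$. Pol\'a\v cik proved that every nonzero
nonnegative solution is strictly positive if $\Om$ is of class $C^2$, or
if $N=2$ and $\Om$ satisfies additional geometric conditions. Our first
theorem gives this conclusion in the plane with no additional condition.
Our second theorem gives it in all higher dimensions for Lipschitz
domains, in particular for convex ones. In fact, the Lipschitz property
is needed only along the segments parallel to the $x_1$-axis that lie in
$\partial\Om$, and the rest of the boundary is arbitrary. On all these
domains, the symmetry and monotonicity theorem of Berestycki and
Nirenberg therefore holds for nonzero nonnegative solutions. On Lipschitz
domains we also allow $f$ to depend on $x_2,\dots,x_N$.
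\end{abstract}

\section{Introduction}

This paper is concerned with nonnegative solutions of the elliptic problem
\begin{alignat}{2}
\De u+f(u)&=0,&\qquad&x\in\Om,\label{eq}\\
u&=0,&&x\in\partial\Om.\label{bc}
\end{alignat}
Here $f:[0,\infty)\to\R$ is locally Lipschitz and $\Om$ is a bounded
domain in $\R^N$, whose points we write as
$x=(x_1,y)\in\R\times\R^{N-1}$. The domain is convex in $x_1$ and
invariant under the reflection about
\[
H_0:=\{x\in\R^N:x_1=0\}.
\]
We ask whether a nonnegative solution which is not identically zero can
vanish at a point of $\Om$.

Let us first recall why this matters and what is known. By the theorem of
Gidas, Ni, and Nirenberg \cite{GNN}, extended to nonsmooth domains by
Berestycki and Nirenberg \cite{BN} and Dancer \cite{Da}, every
\emph{positive} solution satisfies
\begin{equation}\label{symm}
u(-x_1,y)=u(x_1,y)\ \text{ in }\Om,\qquad
u_{x_1}<0\ \text{ in }\Om\cap\{x_1>0\}.
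\end{equation}
If $f(0)\ge0$, the strong maximum principle makes every nonzero
nonnegative solution positive. If $f(0)<0$, it gives no information, and
for $N=1$ interior zeros do occur: $1+\cos x$ solves $u''+u-1=0$ on
$(-3\pi,3\pi)$. Since \eqref{symm} and \eqref{bc} force positivity, our
question is equivalent to asking whether \eqref{symm} holds for all
nonzero nonnegative solutions when $N\ge2$.

Castro and Shivaji \cite{CS} proved positivity on balls. Other domains
were treated, under various regularity and geometric hypotheses, in
\cite{DPR,Fo,HP}. Pol\'a\v cik \cite{P:serrin} then settled the case of
all $C^2$ domains, by means of Serrin's theorem on overdetermined problems
\cite{Se}. For nonsmooth domains, he showed in \cite{P:symm}, under a mild
technical hypothesis, that nonnegative solutions are even in $x_1$ and
that each of their nodal domains is symmetric about a hyperplane parallel
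to $H_0$. In \cite{P:planar} he proved positivity for a large class of
nonsmooth planar domains. This class includes those which are convex in
$y$, strictly convex in $x_1$, or piecewise $C^{1,1}$. In the opposite
direction, solutions with interior zeros exist if $f$ is allowed to depend
on $y$, both on convex polygons \cite{P:symm} and on analytic domains
\cite{PT}. These results are surveyed in \cite{P:survey}. As far as we
know, the question for \eqref{eq}, \eqref{bc} has remained open for
general planar domains and, when $N\ge3$, even for convex ones.

We prove that nonzero nonnegative solutions are strictly positive in each
of the following cases:
\begin{itemize}
\item[(i)] $N=2$, with no further hypothesis;
\item[(ii)] $N\ge3$, and $\Om$ is Lipschitz at the points of those
segments parallel to the $x_1$-axis which lie in $\partial\Om$.
\end{itemize}
Statement (i) is the complete answer in the plane. Statement (ii) covers
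all Lipschitz domains, as well as all domains which are strictly convex in
$x_1$, however irregular.

We now outline the proofs. Suppose that $u$ has an interior zero. The
process of moving hyperplanes then stops before reaching $H_0$, at the
symmetry hyperplane of a nodal domain $G$. The reflection carries a part
of $\partial\Om$ onto a hypersurface $\Ga\subset\Om$ on which
$u=|\nabla u|=0$. This much is in the spirit of \cite{P:symm,FP}. The
difficulty is that $\Ga$ runs into $\partial\Om$, where no smoothness is
available. We regard $v=u\chi_G$ as a subsolution of an obstacle problem,
\[
\De v+f(v)\chi_G=\mu\ge0\quad\text{in }\R^N,
\]
and show that the measure $\mu$ is carried by segments in $\partial\Om$
parallel to the $x_1$-axis. If $\mu=0$, then hyperplanes can be moved in
all directions, $G$ is a ball, and unique continuation gives a
contradiction. If $\mu\ne0$, we find a point of
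$\bar\Ga\cap\partial\Om$ at which these segments have a tangent
hyperplane. The presence of two nodal domains at this point forces $u$ to
grow exactly quadratically there. Both nodal domains survive in the
blow-up limit, whereas unique continuation shows that the limit has only
one.

In the plane, we replace the blow-up by an argument which needs no
regularity of the boundary. The direction of $\nabla u$ and the function
$|\nabla u|^2+2\int_0^uf$ satisfy a system of Cauchy--Riemann type. Using
it on the side of $\Ga$ opposite to $G$, we obtain a one-sided bound on
the slope of $\Ga$. This confines $G$, near an endpoint of $\Ga$, to a
sector of opening less than $\pi$, and there $u$ is too small to be
compatible with $f(0)<0$.

The main results are stated in Section \ref{main}. Section \ref{prelim}
collects facts on linear equations and describes $G$, $\Ga$, and $\mu$.
The blow-up argument is carried out in Section \ref{high} and the planar
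argument in Section \ref{plane}. The appendix contains the proof of a
Taylor expansion used in the planar case.

\section{Main results}\label{main}

Let $e_1=(1,0,\dots,0)$. We say that $\Om$ is \emph{Lipschitz at}
$p\in\partial\Om$ if, in some orthonormal coordinates, $\Om$ coincides
near $p$ with the strict epigraph of a Lipschitz function. Our hypotheses
on the domain are the following.
\begin{itemize}
\item[(D1)] $\Om\subset\R^N$, $N\ge2$, is a bounded domain such that
$(s,y)\in\Om$ whenever $(x_1,y)\in\Om$ and $|s|\le|x_1|$.
\item[(D2)] If a closed segment of positive length parallel to $e_1$ is
contained in $\partial\Om$, then $\Om$ is Lipschitz at each point of this
segment.
\end{itemize}
Solutions are always classical: $u\in C^2(\Om)\cap C(\bar\Om)$.

\begin{theorem}\label{thm1}
Let $N=2$, assume {\rm(D1)}, and let $f:[0,\infty)\to\R$ be locally
Lipschitz. If $u\not\equiv0$ is a nonnegative solution of \eqref{eq},
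\eqref{bc}, then $u>0$ in $\Om$, and consequently \eqref{symm} holds.
\end{theorem}

\begin{theorem}\label{thm2}
Let $N\ge3$, assume {\rm(D1), (D2)}, and let $f:[0,\infty)\to\R$ be
locally Lipschitz. If $u\not\equiv0$ is a nonnegative solution of
\eqref{eq}, \eqref{bc}, then $u>0$ in $\Om$, and consequently
\eqref{symm} holds.
\end{theorem}

If the whole boundary is Lipschitz, spatial homogeneity is not needed.
Consider the problem
\begin{equation}\label{eqy}
\De u+f(y,u)=0\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(F1)] (\emph{Regularity}) $f:\R^{N-1}\times[0,\infty)\to\R$ is
locally Lipschitz.
\item[(F2)] (\emph{Sign}) $f(y,0)<0$ for each $(x_1,y)\in\bar\Om$.
\end{itemize}

\begin{theorem}\label{thm3}
Assume {\rm(D1), (F1), (F2)}, and let $\Om$ be Lipschitz at each boundary
point. Then every nonnegative solution of \eqref{eqy} is positive in
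$\Om$, and consequently satisfies \eqref{symm}.
\end{theorem}

\begin{remark}
(a) Condition (D2) holds for every convex domain. It is void if
$\partial\Om$ contains no segment parallel to $e_1$.

(b) In (F2), the strict inequality cannot be relaxed to $f(y,0)\le0$. This
is shown by an example from \cite{P:symm,PT}. The function
$u=(\cos x_1-\cos\sqrt3y)^2$ solves \eqref{eqy} on the rhombus
$\{|x_1|+\sqrt3|y|<2\pi\}$ with $f(y,u)=4u-8\sin^2\sqrt3y$, and it
vanishes on the lines $x_1=\pm\sqrt3y$.

(c) We do not know whether (D2) can be dropped from Theorem \ref{thm2}.
\end{remark}

In all three theorems, \eqref{symm} follows from positivity by \cite{BN}
(or by Lemma \ref{nodal} below). If $f(0)\ge0$, Theorems \ref{thm1} and
\ref{thm2} follow from the strong maximum principle. If $f(0)<0$, then
\eqref{eq}, \eqref{bc} is a special case of \eqref{eqy}. Therefore,
\emph{in the rest of the paper we assume {\rm(D1), (F1), (F2)}, and $u$ is
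a nonnegative solution of \eqref{eqy}, extended by zero outside $\Om$.}

\section{Linear equations and nodal domains}\label{prelim}

Subsection \ref{linear} lists the facts on linear equations that we use.
In Subsection \ref{moving} we apply the method of moving hyperplanes to
one nodal domain at a time. In Subsection \ref{rightmost} we examine the
rightmost nodal domain of a solution with an interior zero.

We write $B(x,r)$ for an open ball, $B_r=B(0,r)$, $z^+=\max\{z,0\}$,
$\chi_M$ for the characteristic function of $M$, and $\cH^k$ for the
$k$-dimensional Hausdorff measure. The letters $c$, $C$ denote positive
constants which may change from line to line. For $\la\in\R$, a set
$M\subset\R^N$, and a function $z$ on $\R^N$, let
\begin{gather*}
H_\la=\{x:x_1=\la\},\qquad M_\la=\{x\in M:x_1>\la\},\\
P_\la x=(2\la-x_1,y),\qquad V_\la z=z\circ P_\la-z.
\end{gather*}

\subsection{Linear equations}\label{linear}

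For operators $\De+k(x)$ with $k$ bounded, we use the strong maximum
principle, the Harnack inequality, and the standard interior and boundary
estimates \cite{GT}. We also use the Hopf boundary lemma, which is valid
on $C^{1,\alpha}$ domains (see \cite{AN}), and unique continuation: a
solution of $\De w+kw=0$ on a domain which vanishes on a nonempty open
subset vanishes identically \cite[Section 17.2]{Ho}. The following is the
maximum principle for sets of small measure \cite{BN}.

\begin{lemma}\label{small}
Given $\beta,d>0$, there is $\delta>0$ with the following property. Let
$D\subset\R^N$ be an open set of diameter at most $d$ and measure less
than $\delta$. If $w\in W^{2,N}_{\rm loc}(D)\cap C(\bar D)$ satisfies
$\De w+kw\le0$ in $D$, with $|k|\le\beta$, and $w\ge0$ on $\partial D$,
then $w\ge0$ in $D$.
\end{lemma}

The next lemma follows by applying Kato's inequality
$\De w^+\ge\chi_{\{w>0\}}\De w$ to $w=z-\delta$ and letting
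$\delta\searrow0$.

\begin{lemma}\label{kato}
Let $z\in C(\R^N)$ be nonnegative and compactly supported, and let
$D=\{z>0\}$. If $z\in W^{2,1}_{\rm loc}(D)$ and $\De z\ge k$ in $D$ for a
bounded function $k$, then $\De z\ge k\chi_D$ in $\R^N$ in the sense of
distributions.
\end{lemma}

Finally, let $\psi:\R^{N-1}\to\R$ have Lipschitz constant $L$, with
$\psi(0)=0$. For $r>0$ and $\delta\in(0,1)$, consider the domains
\begin{align*}
O_r&=\{(\xi',\xi_N):|\xi'|<r,\ 0<\xi_N-\psi(\xi')<(L+1)r\},\\
O_r^\delta&=\{\xi\in O_r:\xi_N-\psi(\xi')>\delta r\}.
\end{align*}
Note that $O_r$ contains the part of $B_r$ above the graph of $\psi$.

\begin{lemma}\label{lip}
\begin{itemize}
\item[\rm(i)] If $w\ge0$ is harmonic in $O_{2r}$ and vanishes continuously
on the graph of $\psi$, then $\inf_{O_r^\delta}w\ge c\sup_{O_r}w$, where
$c=c(N,L,\delta)>0$.
\item[\rm(ii)] If $w\in H^1_0(O_r)$ and $\De w\in L^2(O_r)$, then the
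normal derivative of $w$ belongs to $L^2(\partial O_r)$. That is, the
distributional Laplacian of the zero extension of $w$ is the sum of
$\chi_{O_r}\De w$ and a measure on $\partial O_r$ having an $L^2$ density
with respect to $\cH^{N-1}$.
\end{itemize}
\end{lemma}

Statement (i) is the Carleson estimate \cite{CFMS} combined with the
Harnack inequality. Statement (ii) is a theorem of Ne\v cas; see
\cite[Theorem 4.24]{Mc}.

\subsection{Moving hyperplanes in a nodal domain}\label{moving}

Let $\beta$ be a Lipschitz constant of $f(y,\cdot)$ on $[0,\max u]$, valid
for all $(x_1,y)\in\bar\Om$. Since $f(y,u(x))$ is locally Lipschitz in
$\Om$, we have $u\in W^{3,p}_{\rm loc}(\Om)\cap
C^{2,\alpha}_{\rm loc}(\Om)$ for all $p<\infty$, $\alpha<1$, and
\begin{equation}\label{lin}
\De u_{x_1}+k(x)u_{x_1}=0\quad\text{in }\Om,\qquad|k|\le\beta.
\end{equation}
By (F2), there are $a_0,\ep_0>0$ such that
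\begin{equation}\label{sub}
\De u\ge a_0\quad\text{in }\{x\in\Om:u(x)\le\ep_0\}.
\end{equation}
On the nodal set $Z=\{x\in\Om:u(x)=0\}$ we have $\nabla u=0$ and
$D^2u\ge0$. Also, $D^2u=0$ almost everywhere on $Z$, so $Z$ has measure
zero by \eqref{sub}.

A \emph{nodal domain} is a connected component of $\{u>0\}$. By
\eqref{sub} and the maximum principle, each nodal domain contains a point
where $u>\ep_0$. By the uniform continuity of $u$, it then contains a ball
of a fixed radius. Hence there are only finitely many nodal domains.

The next lemma is the usual nondegeneracy estimate for the obstacle
problem (see \cite{Ca}).

\begin{lemma}\label{nondeg}
Let $M$ be a union of nodal domains and $p\in\partial M$. For all small
$r>0$, the continuous function $u\chi_M$ is subharmonic in $B(p,r)$ and
\[
\sup_{B(p,r)}u\chi_M\ge\frac{a_0}{2N}\,r^2.
\]
\end{lemma}

\begin{proof}
Let $r$ be so small that $u\le\ep_0$ in $B(p,2r)$. The first statement
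follows from Lemma \ref{kato}. For $x^0\in M\cap B(p,r)$, the function
$u-a_0|x-x^0|^2/(2N)$ is subharmonic in $M\cap B(x^0,r)$, positive at
$x^0$, and nonpositive on $\partial M$. So it is positive somewhere on
$M\cap\partial B(x^0,r)$. Now let $x^0\to p$.
\end{proof}

We formulate the moving hyperplane argument in a way that will apply both
to $u$ and, later, to a truncation of $u$.

\begin{lemma}\label{planes}
Let $z\in C(\R^N)$ be nonnegative and bounded, let $M$ be a bounded
component of $\{z>0\}$, and let $\la_*\in[-\infty,\infty)$. Let $D$ be an
open set containing $M$ and $P_\la(M_\la)$ for all $\la>\la_*$. Assume
that $z\in C^1(D)\cap W^{2,N}_{\rm loc}(D)$ and $\De z+f(y,z)\le0$ in $D$,
with equality in $M$. Then one of the following holds:
\begin{itemize}
\item[\rm(a)] $V_\la z\ge0$ and $z_{x_1}\le0$ in $M_\la$ for each
$\la>\la_*$;
\item[\rm(b)] there is $\la>\la_*$ such that $P_\la M=M$,
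$V_\la z\equiv0$ in $M$, and $z_{x_1}\le0$ in $M_\la$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\la>\la_*$, the function $w=V_\la z$ satisfies $\De w+kw\le0$ in
$M_\la$, with $k$ bounded independently of $\la$. Moreover, $w\ge0$ on
$\partial M_\la\subset\partial M\cup H_\la$. Set
\[
\la_0=\inf\{\la>\la_*:V_\sigma z\ge0\text{ in }M_\sigma
\text{ for all }\sigma\ge\la\}.
\]
Then $z_{x_1}\le0$ in $M_\la$ for $\la>\la_0$. If $\la_0=\la_*$, (a)
holds.

Let $\la_0>\la_*$. By Lemma \ref{small}, $M_{\la_0}\ne\emptyset$, and by
continuity $V_{\la_0}z\ge0$ in $M_{\la_0}$. Suppose that this inequality
is strict everywhere in $M_{\la_0}$. Choose a compact set
$K\subset M_{\la_0}$ such that $M_{\la_0}\setminus K$ has small measure.
For $\la<\la_0$ close to $\la_0$, we have $V_\la z>0$ on $K$, and Lemma
\ref{small} gives $V_\la z\ge0$ in $M_\la\setminus K$. This contradicts
the definition of $\la_0$. Hence, by the strong maximum principle,
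$V_{\la_0}z\equiv0$ in some component $E$ of $M_{\la_0}$.

Since $z_{x_1}\le0$ in $M_{\la_0}$ and $z=0$ on $\partial M$, the segment
$[\la_0,x_1]\times\{y\}$ lies in $M$ for each $(x_1,y)\in E$. Let
$\tilde E$ be the union of these segments and their reflections about
$H_{\la_0}$. It is connected and $z>0$ on it, so $\tilde E\subset M$. If a
ball centered on $H_{\la_0}$ lies in $M$ and meets $E$, then its right
half lies in $E$, and so the whole ball lies in $\tilde E$. This
observation and the identity $z\circ P_{\la_0}=z$ on the closure of
$\tilde E$ show that $\tilde E$ is open and relatively closed in $M$. Thus
$\tilde E=M$ and (b) holds.
\end{proof}

The following description of nodal domains was obtained in \cite{P:symm}
for fully nonlinear equations, under a finiteness hypothesis on the
components of $\Om_\la$. We include a proof, since we do not make that
hypothesis.

\begin{lemma}\label{nodal}
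Each nodal domain $M$ has the form
\[
M=\{(x_1,y):y\in A_M,\ |x_1-\la_M|<h_M(y)\},
\]
where $\la_M\in\R$, $A_M$ is a domain in $\R^{N-1}$, and $h_M$ is positive
and lower semicontinuous. Moreover, $u\circ P_{\la_M}=u$ in $M$ and
$u_{x_1}<0$ in $M_{\la_M}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{planes}, with $D=\Om$ and $\la_*=0$, to the pairs $(u,M)$
and $(u\circ P_0,P_0M)$. If (b) holds for one of them, then $M$ and $u|_M$
are symmetric about some hyperplane $H_{\la_M}$, and $u_{x_1}\le0$ in
$M_{\la_M}$. If (a) holds for both, then $x_1u_{x_1}\le0$ and
$u\circ P_0\ge u$ in $M$. In this case the segment joining any $x\in M$ to
$P_0x$ lies in $M$, and we have the same conclusion with $\la_M=0$.

The monotonicity implies that $M$ is convex in $x_1$. Being open and
connected, $M$ has the stated form, and $M_{\la_M}$ is connected. Since
$u_{x_1}\not\equiv0$ there, \eqref{lin} and the strong maximum principle
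give the strict inequality.
\end{proof}

\subsection{The rightmost nodal domain}\label{rightmost}

\emph{From now on we assume that $Z\ne\emptyset$.} Each theorem will be
proved by deriving a contradiction from this assumption.

Let $\la=\max_M|\la_M|$. Replacing $u$ by $u\circ P_0$ if necessary, we
have $\la=\la_G$ for some nodal domain $G$. In $\Om_\la$, the function
$u_{x_1}$ is nonpositive, and it is negative off the null set $Z$. By the
strong maximum principle, $u_{x_1}<0$ in $\Om_\la$. Therefore
\begin{equation}\label{cap}
u>0\quad\text{in }\Om\cap\{x_1\ge\la\}.
\end{equation}
If $\la$ were zero, the same would apply to $u\circ P_0$ and $Z$ would be
empty. Hence $\la>0$. We fix this $\la$ and $G$, and set
\begin{gather*}
A=A_G,\qquad\ga=\la-h_G,\qquad\Ga=\{(\ga(y),y):y\in A\},\\
\om=\{y:(\la,y)\in\Om\},\qquad
I_y=\bar G\cap(\R\times\{y\})\quad(y\in\partial A).
\end{gather*}
Each $I_y$ is a closed segment centered at $(\la,y)$, possibly a single
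point. By \eqref{cap},
\begin{equation}\label{Aom}
A\subset\om,\qquad\partial A\cap\om=\emptyset.
\end{equation}

In the next proof we locate the nodal set by applying the implicit
function theorem to a first derivative of $u$, as in
\cite[proof of Lemma 4.5]{FP}.

\begin{lemma}\label{gamma}
\begin{itemize}
\item[\rm(i)] $\Ga\subset Z$, $\ga\in C^1(A)$, and $u_{x_1x_1}>0$ on
$\Ga$.
\item[\rm(ii)] There is a nodal domain $G'\ne G$ such that
$A\subset A_{G'}$ and $\ga=\la_{G'}+h_{G'}$ on $A$.
\item[\rm(iii)] $I_y\subset\partial\Om$ for each $y\in\partial A$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\la>0$, we have $|\ga|<\la+h_G$ on $A$. So (D1) gives
$\Ga\subset\Om$, whence $\Ga\subset Z$.

Let $x^0=(x_1^0,y^0)$ be any point of $\partial G\cap\Om$ with
$x_1^0<\la$. By \eqref{sub}, $\partial_e^2u(x^0)>0$ for some unit vector
$e$. Hence there is a connected neighborhood
$B\subset\Om\cap\{x_1<\la\}$ of $x^0$ which the $C^{1,\alpha}$
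hypersurface $S=\{x\in B:\partial_eu=0\}$ divides into two domains
$B^\pm$. As $Z\cap B\subset S$, each of $B^\pm$ lies in a nodal domain,
and one of them, say $B^+$, lies in $G$. If $B^-$ did too, then $u_{x_1}$
would be positive in $B\setminus S$ and zero at $x^0$, against the strong
maximum principle. So $B^-$ lies in a nodal domain $G'\ne G$.

The Hopf lemma, applied to $u_{x_1}$ in $B^+$, gives $D^2u(x^0)e_1\ne0$.
Since $D^2u(x^0)\ge0$, this implies $u_{x_1x_1}(x^0)>0$. We may thus take
$e=e_1$ above. Then $S$ is a $C^1$ graph over a neighborhood of $y^0$,
with $u_{x_1}>0$ on its right and $u_{x_1}<0$ on its left. By Lemma
\ref{nodal}, the right side is $B^+$, the point $y^0$ belongs to
$A\cap A_{G'}$, and near $y^0$ the hypersurface $S$ is the graph of both
$\ga$ and $\la_{G'}+h_{G'}$. This proves (i). It also proves (ii), since
$G'$ is locally constant along the connected set $\Ga$.

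Let $y\in\partial A$. We have just shown that no point of $I_y$ with
$x_1<\la$ belongs to $\Om$. By \eqref{Aom} and (D1), neither does any
point of $I_y$ with $x_1\ge\la$.
\end{proof}

We now introduce the functions
\[
v=u\chi_G,\qquad\tilde v=u-v,\qquad
\varphi_t(x)=\frac{(v(x)-v(x-te_1))^+}{t}\quad(0<t<1),
\]
and the distribution
\[
\mu=\De v+f(y,v)\chi_G .
\]

\begin{lemma}\label{measure}
\begin{itemize}
\item[\rm(i)] The function $\varphi_t$ vanishes outside $G$. There is a
constant $C$, independent of $t$, such that $\varphi_t\le C$ and
$\De\varphi_t\ge-C$ in $\R^N$.
\item[\rm(ii)] $\mu$ is a finite nonnegative measure. It is concentrated
on the union of those segments $I_y$, $y\in\partial A$, which have
positive length.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{kato}, $\mu$ is a nonnegative measure, and it is supported
in $\bar G$. In the cylinder $\R\times A$, the boundary of $G$ is
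$\Ga\cup P_\la\Ga$. Since $u=|\nabla u|=0$ on $\Ga$ and
$v\circ P_\la=v$, we have $v\in C^{1,1}_{\rm loc}(\R\times A)$ and $\mu=0$
in $\R\times A$. Thus $\mu$ is concentrated on
$\bigcup_{y\in\partial A}I_y$.

By (F2), $\De v\le-f(y,v)$ in $\R\times A$, with equality in $G$. Hence
$\De\varphi_t\ge-\beta\varphi_t$ in the set $\{\varphi_t>0\}\subset G$. By
Lemma \ref{kato}, the same inequality holds in $\R^N$. Since $v(\cdot,y)$
increases up to $\la$ and decreases afterwards,
$\int\varphi_t(x_1,y)\,dx_1\le v(\la,y)$. So the functions $\varphi_t$ are
bounded in $L^1(\R^N)$. The mean value inequality for the subharmonic
function $e^{s\sqrt\beta}\varphi_t(x)$ of $(x,s)\in\R^{N+1}$ now gives
(i).

Let $d=\la+t/2-x_1$. The function $\varphi_t$ has compact support and
vanishes for $d\le0$. By (i) and the maximum principle,
$\varphi_t\le C(2d-d^2)$ in the slab $0<d<1$. Letting $t\to0$ and using
the symmetry of $v$, we obtain
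\begin{equation}\label{ux}
|u_{x_1}|\le C|x_1-\la|\quad\text{in }G.
\end{equation}
Take $\zeta\in C_c^\infty(\R)$ with $\zeta\ge0$ and $\zeta(0)=1$, and let
$\zeta_\ep(x)=\zeta((x_1-\la)/\ep)$. By \eqref{ux},
\[
\mu(H_\la)\le\int\zeta_\ep\,d\mu
=\int_G\bigl(f(y,u)\zeta_\ep-u_{x_1}\partial_{x_1}\zeta_\ep\bigr)\,dx
\le C\ep .
\]
Thus $\mu(H_\la)=0$. The segments $I_y$ of length zero lie in $H_\la$, so
(ii) is proved.
\end{proof}

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{high}

We keep the assumptions and notation of Subsection \ref{rightmost}. The
first lemma takes the place of the appeal to Serrin's theorem in
\cite{P:serrin}.

\begin{lemma}\label{ball}
If $f$ is independent of $y$, then $\mu\ne0$.
\end{lemma}

\begin{proof}
Suppose that $\mu=0$. Then $\De v$ is bounded, so
$v\in C^1(\R^N)\cap W^{2,N}(\R^N)$, and
\[
\De v+f(v)=f(0)\chi_{\R^N\setminus G}\le0\quad\text{in }\R^N.
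\]
Lemma \ref{planes} therefore applies to $(v,G)$, with $D=\R^N$ and
$\la_*=-\infty$, after any rotation of coordinates. Alternative (a) is
impossible, because $v$ is positive in the bounded set $G$ and zero on its
boundary. Hence $G$ and $v$ have a hyperplane of symmetry in each
direction. All these hyperplanes contain the barycenter $x^0$ of $G$, so
$v$ is radial about $x^0$. Being convex in $x_1$, the domain $G$ is a ball
$B(x^0,\rho)$. Thus $u=R(|x-x^0|)$ in $G$, where
\begin{equation}\label{ode}
R''+\frac{N-1}{r}R'+f(R)=0,\qquad R(\rho)=R'(\rho)=0.
\end{equation}

Redefine $f$ outside $[0,\max u]$ so that it is globally Lipschitz on
$\R$, and continue $R$ to $(0,\infty)$ as a solution of \eqref{ode}. By
unique continuation, $u=R(|x-x^0|)$ throughout $\Om$. The function
$\frac12(R')^2+\int_0^Rf$ vanishes at $r=\rho$ and has derivative
$-(N-1)(R')^2/r$. Since $N\ge2$ and $R''(\rho)=-f(0)\ne0$, it is negative
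for all $r>\rho$. Consequently, $R(r)\ne0$ for $r>\rho$. On the other
hand, the open set $\Om$ contains $\Ga\subset\partial G$. So a point of
$\bar\Om$ farthest from $x^0$ lies on $\partial\Om$ at a distance $r>\rho$
from $x^0$, and the boundary condition gives $R(r)=0$. This is a
contradiction.
\end{proof}

\begin{definition}
A point $y^0\in\partial A$ is \emph{flat} if there is a unit vector
$\nu\in\R^{N-1}$ with the following property. For each $\delta>0$ there is
$r>0$ such that the sets
\[
C^\pm=\{y:\pm(y-y^0)\cdot\nu>\delta|y-y^0|,\ |y-y^0|<r\}
\]
satisfy $A\cap C^-=\emptyset$ and $\mu(\R\times C^+)=0$.
\end{definition}

\begin{lemma}\label{exist}
Assume that $N\ge3$, {\rm(D2)} holds, and $\mu\ne0$. Then there is a flat
point $y^0\in\partial A$ such that $I_{y^0}$ has positive length.
\end{lemma}

\begin{proof}
We first show that $\mu$ is absolutely continuous with respect to
$\cH^{N-1}$. By Lemmas \ref{gamma}(iii), \ref{measure}(ii), and (D2), it
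suffices to do so near a point $p\in\partial\Om$ at which $\Om$ is
Lipschitz. Lemma \ref{kato} applied to $\tilde v$, together with the fact
that $Z$ is a null set, gives
\[
0\le\mu\le\De u+f(y,u)\chi_\Om\quad\text{in }\R^N.
\]
Testing the equation with $(u-\delta)^+$ and letting $\delta\to0$ shows
that $u\in H^1_0(\Om)$. So Lemma \ref{lip}(ii) applies to $\zeta u$, where
$\zeta$ is a cutoff function with small support, equal to $1$ near $p$. It
shows that near $p$ the measure on the right has a density with respect to
$\cH^{N-1}$ on $\partial\Om$, as desired.

For $\ep>0$, let $E$ be the compact set of all $y\in\partial A$ such that
$I_y$ has length at least $2\ep$. If $\ep$ is small, then
$\mu(\R\times E)>0$. Hence $\cH^{N-1}(\R\times E)>0$, and so
$\cH^{N-2}(E)>0$. Fix $\bar y\in E$ such that each neighborhood of
$\bar y$ meets $E$ in a set of positive $\cH^{N-2}$-measure.

The domain $\Om$ is Lipschitz at $(\la,\bar y)$. Thus there are
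$r_0\in(0,\ep)$ and an open circular cone with vertex $0$, whose
intersection $\cK$ with $B_{r_0}$ satisfies
\[
x+\cK\subset\Om,\quad(x-\cK)\cap\Om=\emptyset\qquad
(x\in\partial\Om,\ |x-(\la,\bar y)|<2r_0).
\]
Let $y\in E$, $|y-\bar y|<r_0$, and $(s,\eta)\in\cK$. Applying the first
relation to $x=(\la-s,y)\in I_y$ and the second to $x=(\la+s,y)\in I_y$,
we get $y+\eta\in\om$ and $y-\eta\notin\om$. In suitable orthonormal
coordinates $y=(z,t)\in\R^{N-2}\times\R$, the projection of $\cK$ to
$\R^{N-1}$ contains a set $\cK'=\{(z,t):t>L|z|,\ |(z,t)|<r_1\}$ with
$L,r_1>0$. Therefore
\begin{equation}\label{cones}
y+\cK'\subset\om,\quad(y-\cK')\cap\om=\emptyset\qquad
(y\in E,\ |y-\bar y|<r_0).
\end{equation}
By \eqref{Aom}, $E\cap\om=\emptyset$. It follows that the intersection of
$E$ with a small closed ball about $\bar y$ is the graph of a Lipschitz
function $\phi$ over a compact set $T\subset\R^{N-2}$ of positive Lebesgue
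measure. Extend $\phi$ to a Lipschitz function on $\R^{N-2}$. Let
$z^0\in T$ be a density point of $T$ at which $\phi$ is differentiable,
and let $\ell$ be the affine function tangent to $\phi$ at $z^0$. Put
$y^0=(z^0,\phi(z^0))\in E$, and let $\nu$ be the unit normal to the graph
of $\ell$ with positive $t$-component.

Consider $y=(z,t)$ with $r=|y-y^0|\to0$. There is $z'\in T$ with
$|z-z'|=o(r)$, and the point $y'=(z',\phi(z'))\in E$ satisfies
$y-y'=(0,t-\ell(z))+o(r)$. If $\pm(y-y^0)\cdot\nu>\delta r$, then
$\pm(t-\ell(z))>\delta r$, and so $y\in y'\pm\cK'$ for small $r$. By
\eqref{cones}, $C^+\subset\om$ and $C^-\cap\om=\emptyset$ when the radius
of these cones is small. By \eqref{Aom}, $C^+$ misses $\partial A$ and
$C^-$ misses $A$. Hence $y^0$ is flat.
\end{proof}

The main step is the following lemma, whose proof occupies the next
subsection.

\begin{lemma}\label{noflat}
There is no flat point $y^0\in\partial A$ such that $\Om$ is Lipschitz at
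each point of $I_{y^0}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm2}]
If $Z\ne\emptyset$, then $\mu\ne0$ by Lemma \ref{ball}. In view of (D2),
the point provided by Lemma \ref{exist} contradicts Lemma \ref{noflat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose that $Z\ne\emptyset$. If $\mu=0$, or if $N=2$ (so that $A$ is an
interval), then for any unit vector $\nu$ a minimizer of $y\cdot\nu$ over
$\bar A$ is flat. In the remaining case, a flat point exists by Lemma
\ref{exist}. Either way, we have a contradiction to Lemma \ref{noflat}.
\end{proof}

\subsection{Proof of Lemma \ref{noflat}}

Suppose that such a point $y^0$ exists. Since $\ga$ is bounded, there is
$p\in I_{y^0}\cap\bar\Ga$. By Lemma \ref{gamma},
$p\in\partial\Om\cap\partial G\cap\partial G'$. In this subsection we
place the origin at $p$ and identify $\nu$ with $(0,\nu)\in\R^N$. By Lemma
\ref{nondeg}, $v$ and $\tilde v$ are subharmonic near the origin, and for
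small $r$
\begin{equation}\label{lower}
\sup_{B_r}v\ge cr^2,\qquad\sup_{B_r}\tilde v\ge cr^2.
\end{equation}

\begin{lemma}\label{growth}
For all small $r>0$, one has $\sup_{B_r}u\le Cr^2$.
\end{lemma}

\begin{proof}
Near the origin, $\Om$ is a Lipschitz epigraph, and we use the notation of
Lemma \ref{lip}. Let $w$ be the harmonic function in $O_{2r}$ with
boundary values $u$. Since $\De u$ is bounded in $\Om$, we have
$|u-w|\le Cr^2$ in $O_{2r}$. By Lemma \ref{lip}(i), for each
$\delta\in(0,1)$ there is $K$, independent of $r$, such that
\begin{equation}\label{large}
\sup_{B_r}u\ge Kr^2
\end{equation}
implies $u>0$ in $O_r^\delta$. The connected set $O_r^\delta$ then either
lies in $G$ or is disjoint from $G$. So one of the functions $v$,
$\tilde v$, call it $z$, vanishes in $B_r$ outside a set of measure at
most $C\delta r^N$. By the mean value inequality,
$\sup_{B_{r/2}}z\le C_1\delta\sup_{B_r}z$, with $C_1$ independent of
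$\delta$ and $r$. Fix $\delta$ such that $C_1\delta\le1/16$, and set
\[
m(r)=r^{-4}\sup_{B_r}v\,\sup_{B_r}\tilde v .
\]
If \eqref{large} holds, then $m(r/2)\le m(r)$. If it fails, then
$m(r/2)\le16K^2$. Hence $m$ is bounded as $r\to0$, and the lemma follows
from \eqref{lower}.
\end{proof}

Let $u_r(x)=u(rx)/r^2$ and $v_r(x)=v(rx)/r^2$. By Lemma \ref{growth} and
the H\"older estimates up to a boundary satisfying a uniform exterior cone
condition \cite[Section 8.10]{GT}, the functions $u_r$ are locally bounded
and equicontinuous as $r\to0$. So are the functions $v_r$, because any
segment joining a point of $G$ to a point outside $G$ contains a zero of
$u$. Along a sequence $r\to0$, we thus have $u_r\to u_0$ and $v_r\to v_0$
locally uniformly in $\R^N$. We may also assume that the rescaled
Lipschitz functions describing $\partial\Om$ converge locally uniformly.
Let $\Om^0$ be the strict epigraph of their limit, and let
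$a=-f(y^0,0)>0$. Then $0\in\partial\Om^0$ and
\begin{equation}\label{limit}
\De u_0=a\ \text{ in }\Om^0,\qquad u_0=0\ \text{ outside }\Om^0,\qquad
0\le v_0\le u_0\le C|x|^2.
\end{equation}
Moreover, by \eqref{lower},
\begin{equation}\label{two}
v_0(u_0-v_0)\equiv0,\qquad v_0\not\equiv0,\qquad u_0-v_0\not\equiv0 .
\end{equation}
In particular, $v_0=u_0$ and $\De v_0=a$ in $\{v_0>0\}$. Let
$\Pi=\{x:x\cdot\nu>0\}$. Since $y^0$ is flat,
\begin{equation}\label{half}
v_0=0\ \text{ outside }\Pi,\qquad\De v_0\in L^\infty(\Pi).
\end{equation}

The next lemma is a case of the classification of global solutions of the
obstacle problem in a half-space; see \cite{SU}. We give a direct proof.

\begin{lemma}\label{oned}
The function $v_0$ depends only on $x\cdot\nu$.
\end{lemma}

\begin{proof}
By \eqref{half} and the reflection principle, the odd extension of
$v_0|_\Pi$ has bounded Laplacian in $\R^N$. By \eqref{limit} and interior
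$C^{1,\alpha}$ estimates, $v_0\in C^1(\bar\Pi)$, $|\nabla v_0|\le C|x|$ in
$\Pi$, and the functions $v^R(x)=v_0(Rx)/R^2$, $R\ge1$, form a precompact
family in $C^1_{\rm loc}(\bar\Pi)$.

Let $e\perp\nu$ and $w=(\partial_ev_0)^+$. This function is continuous on
$\bar\Pi$ and vanishes on $\partial\Pi$. Where $w>0$, we have $v_0>0$, and
so $w$ is harmonic. Thus $w$ is subharmonic in $\Pi$. Comparing $w$ in
$\Pi\cap B_{2R}$ with the harmonic function which is zero on the flat part
of the boundary and $2CR$ on the spherical part, we see that
\[
\sigma:=\sup_\Pi\frac{w(x)}{x\cdot\nu}<\infty .
\]
Suppose that $\sigma>0$. Take $R_j\to\infty$ such that
$v^{R_j}\to v^\infty$ in $C^1_{\rm loc}(\bar\Pi)$. The functions
\[
z_j(x)=\sigma\,x\cdot\nu-w(R_jx)/R_j
\]
are nonnegative and superharmonic in $\Pi$, and they converge to
$z=\sigma\,x\cdot\nu-(\partial_ev^\infty)^+$. If $z\not\equiv0$, then on a
fixed closed ball in $\Pi$ the $z_j$ are bounded below by a positive
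constant for large $j$. Comparison with a fixed harmonic function and the
Hopf lemma give $z_j\ge c\,x\cdot\nu$ in $\Pi\cap B_1$, with $c>0$
independent of $j$. This means that $w\le(\sigma-c)\,x\cdot\nu$ in
$\Pi\cap B_{R_j}$ for all large $j$, contrary to the definition of
$\sigma$.

Hence $z\equiv0$, that is, $\partial_ev^\infty=\sigma\,x\cdot\nu$ in
$\Pi$. But then $v^\infty$ is affine and nonconstant on the lines in $\Pi$
parallel to $e$, which is impossible as $v^\infty\ge0$. Thus $\sigma=0$.
We have shown that $\partial_ev_0\le0$ for all $e\perp\nu$, and this
proves the lemma.
\end{proof}

By Lemma \ref{oned}, on a component of the nonempty open set
$\{v_0>0\}\subset\Om^0\cap\Pi$ we have $u_0=v_0=q(x\cdot\nu)$, where $q$
is a polynomial with $q''=a$. The function $u_0-q(x\cdot\nu)$ is harmonic
in the domain $\Om^0$, so it vanishes identically there. Hence
$q(x\cdot\nu)=0$ on $\partial\Om^0$. Since $\partial\Om^0$ is connected
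and contains the origin, it follows that $q(0)=0$ and
$\partial\Om^0\subset\partial\Pi$. As $\Om^0$ is a Lipschitz epigraph
which meets $\Pi$, we get $\Om^0=\Pi$.

Now $q$ is strictly convex and nonnegative on $[0,\infty)$, with $q(0)=0$.
Thus $u_0>0$ in $\Pi$. By \eqref{two}, $\Pi$ is then the disjoint union of
the nonempty open sets $\{v_0>0\}$ and $\{u_0-v_0>0\}$. This contradiction
proves Lemma \ref{noflat}.

\section{Proof of Theorem \ref{thm1}}\label{plane}

In this section $N=2$, $f$ is independent of $y$, and $a:=-f(0)>0$. We
again use the assumptions and notation of Subsection \ref{rightmost}.
Write
\[
A=(b_0,b),\qquad\la'=\la_{G'},\qquad g=\la'+h_{G'},\qquad
D=G'\cap\{x_1>\la'\}.
\]
Thus $g$ is a bounded lower semicontinuous function on the open interval
$A_{G'}\supset A$, we have $g=\ga$ on $A$, and
\[
u_{x_1}<0\quad\text{in}\quad
D=\{(x_1,y):y\in A_{G'},\ \la'<x_1<g(y)\}.
\]
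Our aim is to bound $\ga'$ from above near $b$. The first two lemmas
provide a point of $\partial G'$, lying beyond the end of $\Ga$, near
which $\nabla u$ can be controlled.

\begin{lemma}\label{beyond}
One has $b\in A_{G'}$.
\end{lemma}

\begin{proof}
The rectangle $[\la',\la]\times A$ lies in $G'\cup\Ga\cup G$. If
$b\notin A_{G'}$, its side $[\la',\la]\times\{b\}$ lies in
$\partial G\cup\partial G'$, so $u=0$ there. By Lemma \ref{nodal},
repeated even reflections extend $u$ from this rectangle to a nonnegative
solution $\hat u$ of \eqref{eq} in $\R\times A$, which is periodic in
$x_1$ and vanishes continuously on $\{y=b\}$. By boundary regularity,
$\hat u$ is of class $C^2$ up to this line, and the equation gives
$\hat u_{yy}=a>0$ on it. Hence $\hat u$ is strictly convex in $y$ in some
strip $\R\times[b-\ep,b]$. Being nonnegative and zero at $y=b$, it is
positive for $b-\ep<y<b$. This contradicts $u(\ga(y),y)=0$.
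\end{proof}

\begin{lemma}\label{touch}
There is $y^*\in A_{G'}$, $y^*>b$, such that, with $q=(g(y^*),y^*)$,
\begin{equation}\label{sqrt}
u(q-te_1)\le C\,u_{x_1}^2(q-te_1)\quad\text{for all small }t>0.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{beyond}, there is a nondegenerate compact interval
$J\subset A_{G'}\cap(b,\infty)$. Let $y_c$ be its center. For large $k$,
the lower semicontinuous function $g(y)+k(y-y_c)^2$ attains its minimum
over $J$ at an interior point $y^*$. Thus a parabola touches the graph of
$g$ from the left at $q$. Consequently, there is an open disk $B\subset D$
with $q\in\partial B$, whose inner normal at $q$ has negative first
component. In particular, $\dist(q-te_1,\partial B)\ge ct$ and
$q-te_1\in B$ for small $t>0$.

Let $U(t)=u(q-te_1)$, so that $U'(t)=-u_{x_1}(q-te_1)$. The function
$-u_{x_1}$ is a positive solution of \eqref{lin} in $B$. The barrier from
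the Hopf lemma and the Harnack inequality give, for each $\theta\in(0,1)$
and small $t$,
\begin{equation}\label{hopf}
U'(t)\ge ct,\qquad U'(s)\le C_\theta U'(t)\quad(\theta t\le s\le t).
\end{equation}

Fix $\kappa>1$ so large that, for small $t$, the segment
$\{g(y^*)-\kappa t\}\times[y^*-t,y^*+t]$ lies in $B$ at a distance at
least $ct$ from $\partial B$. Since $u\ge0$ and $\De u$ is bounded in $B$,
the Harnack inequality gives $u\le C(U(t)+t^2)$ on this segment. Each
point of $G'\cap B(q,t)$ is reached from the segment by moving within $D$
in the direction $e_1$, along which $u$ decreases. Hence
\[
S(t):=\sup_{B(q,t)}u\chi_{G'}\le C(U(t)+t^2).
\]
By Lemma \ref{nondeg}, $u\chi_{G'}$ is subharmonic in $B(q,t)$, and it
vanishes on the ray $q+[0,\infty)e_1$. Let $(r,\vartheta)$,
$0<\vartheta<2\pi$, be polar coordinates about $q$ in the complement of
this ray. The harmonic function
$2S(t)(r/t)^{1/3}\sin(\vartheta/3+\pi/6)$ dominates $u\chi_{G'}$ on the
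boundary of the slit disk, hence also inside. So
$U(\theta t)\le2\theta^{1/3}S(t)$, and we can fix $\theta$ such that
\[
U(\theta t)\le\tfrac12(U(t)+t^2).
\]
By \eqref{hopf}, $U(t)-U(\theta t)\le CtU'(t)$. Adding these inequalities
and using \eqref{hopf} once more, we obtain
$U(t)\le t^2+CtU'(t)\le CU'(t)^2$.
\end{proof}

On $D$ we define the $C^1$ functions
\[
\Theta=\arctan\frac{u_y}{u_{x_1}},\qquad Q=|\nabla u|^2+2F(u),\quad
\text{where }F(s)=\int_0^sf .
\]
We have $|\nabla u|^2\nabla\Theta=u_{x_1}\nabla u_y-u_y\nabla u_{x_1}$
and, by \eqref{eq}, $\frac12\nabla Q=D^2u\,\nabla u-\De u\,\nabla u$.
Comparing components, we find
\begin{equation}\label{CR}
Q_{x_1}=-2|\nabla u|^2\Theta_y,\qquad Q_y=2|\nabla u|^2\Theta_{x_1}.
\end{equation}
These relations are familiar from steady planar Euler flows, where $-Q/2$
is the pressure. For their use in rigidity theorems, see \cite{GXX,GLXX}.

Since $\nabla u=0$ and $u_{x_1x_1}>0$ on $\Ga$, the quotient $u_y/u_{x_1}$
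extends continuously to $\Ga$. Differentiating $u_{x_1}(\ga(y),y)=0$, we
see that its value there is
\begin{equation}\label{slope}
u_{x_1y}/u_{x_1x_1}=-\ga'.
\end{equation}
Fix $y_*\in A$ and a number $s$ with $\la'<s<\min_{[y_*,y^*]}g$. Set
\[
W=\{(x_1,y):y_*<y<y^*,\ s<x_1<g(y)\}\subset D.
\]

\begin{lemma}\label{angle}
There is $\Theta_0\in(0,\pi/2)$ such that $|\Theta|\le\Theta_0$ in
$W\cap\{Q<0\}$.
\end{lemma}

\begin{proof}
Let $T\subset D$ be the union of the three segments
\[
[s,g(y_*))\times\{y_*\},\qquad\{s\}\times[y_*,y^*],\qquad
[s,g(y^*))\times\{y^*\}.
\]
Then $\partial W\setminus T\subset\partial G'$, so $u=0$ on
$\partial W\setminus T$. The quotient $u_y/u_{x_1}$ is continuous on $T$
and has a finite limit at the endpoint $(g(y_*),y_*)\in\Ga$. At the points
of $T\cap\{Q<0\}$ close to the other endpoint $q$, \eqref{sqrt} gives
$|\nabla u|^2\le-2F(u)\le Cu\le Cu_{x_1}^2$. Hence there is
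$\Theta_0\in(0,\pi/2)$ such that $|\Theta|\le\Theta_0$ on $T\cap\{Q<0\}$.

For $\ep>0$, consider the following $C^1$ functions on $W$:
\[
\phi=\bigl((\Theta-\Theta_0-\ep)^+\bigr)^2,\qquad
\psi=\bigl((-Q-\ep)^+\bigr)^2 .
\]
Let $E=\{x\in W:\phi\psi>0\}$. On $\bar E$ we have $2F(u)\le-\ep$, so
$\bar E$ does not meet $\partial W\setminus T$. By the choice of
$\Theta_0$, it does not meet $T$ either. Thus $\bar E$ is a compact subset
of $W$.

The continuous vector field $\phi\,(\psi_y,-\psi_{x_1})$ vanishes outside
$E$, and its distributional divergence is
$\phi_{x_1}\psi_y-\phi_y\psi_{x_1}$. Therefore, by \eqref{CR},
\begin{align*}
0&=\int_W(\phi_{x_1}\psi_y-\phi_y\psi_{x_1})\,dx\\
&=-8\int_E(\Theta-\Theta_0-\ep)(-Q-\ep)\,
|\nabla u|^2|\nabla\Theta|^2\,dx .
\end{align*}
Hence $\nabla\Theta=0$ in $E$, and by \eqref{CR} also $\nabla Q=0$ in $E$.
So $\phi\psi$ is a positive constant on each component of $E$. Since it
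vanishes on $\partial E$, the set $E$ is empty. The same argument applies
with $-\Theta$ in place of $\Theta$. Letting $\ep\to0$ completes the
proof.
\end{proof}

We next relate the sign of $Q$ to the curvature of $\Ga$.

\begin{lemma}\label{bound}
The function $\ga'$ is bounded from above on $(y_*,b)$.
\end{lemma}

\begin{proof}
Let $y^0\in(y_*,b)$ and $x^0=(\ga(y^0),y^0)$. As shown in the appendix,
there is a polynomial $P$ of degree at most three such that
\begin{equation}\label{taylor}
\De P=a,\qquad|D^j(u-P)(x)|\le C|x-x^0|^{7/2-j}\quad(j=0,1,2)
\end{equation}
near $x^0$. In particular, $D^2u$ is differentiable at $x^0$, so
$\ga''(y^0)$ exists by \eqref{slope}.

Choose orthonormal coordinates $(\xi,\eta)$ centered at $x^0$, with the
$\eta$-axis normal to $\Ga$ and pointing into $D$. Then $\Ga$ is given by
\[
\eta=\tfrac12\kappa\xi^2+o(\xi^2),\qquad
\kappa=-\ga''(y^0)\bigl(1+\ga'(y^0)^2\bigr)^{-3/2}.
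\]
Since $u=|\nabla u|=0$ on $\Ga$,
\[
P=\tfrac12a\eta^2+c_0\xi^3+c_1\xi^2\eta+c_2\xi\eta^2+c_3\eta^3 .
\]
The condition $u_\eta=0$ on $\Ga$ gives $c_1=-a\kappa/2$, and $\De P=a$
gives $c_3=-c_1/3=a\kappa/6$. On the line $\xi=0$ we have
\[
u=\tfrac12a\eta^2+c_3\eta^3+o(\eta^3),\quad
u_\eta=a\eta+3c_3\eta^2+o(\eta^2),\quad u_\xi=O(\eta^2).
\]
As $F(u)=-au+O(u^2)$, it follows that on this line
\[
Q=4ac_3\eta^3+o(\eta^3)=\tfrac23a^2\kappa\eta^3+o(\eta^3).
\]
Thus, if $\ga''(y^0)>0$, then $x^0$ is a limit of points of
$W\cap\{Q<0\}$. In that case Lemma \ref{angle} and \eqref{slope} give
$|\ga'(y^0)|\le\tan\Theta_0$.

We have shown that $\ga'$ is differentiable on $(y_*,b)$, and that
$\ga''\le0$ wherever $\ga'>\tan\Theta_0$. Therefore
$\ga'\le\max\{\ga'(y_*),\tan\Theta_0\}$ on $(y_*,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $Z\ne\emptyset$. By Lemma \ref{bound}, there is $K>0$ such
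that the bounded function $\ga(y)-Ky$ is nonincreasing on $(y_*,b)$. Hence
$p_1=\lim_{y\nearrow b}\ga(y)$ exists, and $\ga(y)\ge p_1-K(b-y)$ on
$(y_*,b)$. The point $p=(p_1,b)$ belongs to $\partial G$, and
$G\cap\{y>y_*\}$ is contained in the sector
\[
\Sigma=\{(x_1,y):y<b,\ x_1>p_1-K(b-y)\},
\]
whose opening $2\vartheta_0$ is less than $\pi$. Choose
$1<\alpha<\alpha'<2$ with $\alpha'\vartheta_0<\pi/2$, and
$r_0\in(0,b-y_*)$. In polar coordinates about $p$, with $\vartheta$
measured from the bisector of $\Sigma$, let
$w=r^\alpha\cos\alpha'\vartheta$. Then
\[
w\ge cr^\alpha,\qquad
\De w=(\alpha^2-\alpha'^2)r^{\alpha-2}\cos\alpha'\vartheta\le-c
\quad\text{in }\Sigma\cap B(p,r_0).
\]
The functions $\varphi_t$ vanish on the two sides of this truncated
sector. By Lemma \ref{measure}(i) and the maximum principle,
$\varphi_t\le Cw$ in it, with $C$ independent of $t$. Letting $t\to0$, we
obtain
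\[
u_{x_1}\le C|x-p|^\alpha\quad\text{in }G\cap B(p,r_0).
\]
For small $r$ and $x=(x_1,y)\in G\cap B(p,r)$, we have
$p_1-Kr\le\ga(y)<x_1<p_1+r$. Integrating $u_{x_1}$ from $(\ga(y),y)$ to
$x$, we get
\[
\sup_{B(p,r)}v\le Cr^{1+\alpha}.
\]
Since $\alpha>1$, this contradicts Lemma \ref{nondeg}. Hence
$Z=\emptyset$, and the theorem is proved.
\end{proof}

\section{Appendix: Proof of (\ref{taylor})}

The argument is classical (cf.\ \cite{Be}). Place the origin at $x^0$. In
a small disk $B_\rho$ we have $\De u=a+k$, where $k=f(0)-f(u)$. Since
$u(0)=|\nabla u(0)|=0$, we have $|k(x)|\le C|x|^2$, and the Lipschitz
constant of $k$ on $B_r$ is at most $Cr$. Let $T(x,z)$ be the third-order
Taylor polynomial of $\log|x-z|$ with respect to $x$ at $x=0$. It is
harmonic in $x$. Set
\[
w(x)=\frac1{2\pi}\int_{B_\rho}\bigl(\log|x-z|-T(x,z)\bigr)k(z)\,dz .
\]
The integral converges, because $T(x,z)=O(|z|^{-3})$ as $z\to0$, and
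$\De w=k$ in $B_\rho$. The expression in parentheses is homogeneous of
degree zero in $(x,z)$, so the region $|z|<2|x|$ contributes $O(|x|^4)$.
For $|z|\ge2|x|$ this expression is $O(|x|^4|z|^{-4})$, so the remaining
region contributes $O(|x|^4\log(1/|x|))$.

The function $u-w-a|x|^2/4$ is harmonic. Let $P$ be the sum of its
third-order Taylor polynomial and $a|x|^2/4$. Then $\De P=a$ and
$|u-P|\le C|x|^{7/2}$. The estimates for $j=1,2$ follow from the interior
Schauder estimates for $\De(u-P)=k$ on the disks $B_r$.

\end{document}
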